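\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rque}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathbb F_2}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title[Degenerations of AdS-spacetimes]{Degenerations of globally hyperbolic AdS-spacetimes: trees and necks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the moduli space of maximal globally hyperbolic anti-de Sitter spacetimes of dimension $n+1\geq 4$ with a given closed Cauchy hypersurface $M$, whose fundamental group is Gromov hyperbolic. We show that this space is compact unless $M$ contains an embedded $\pi_1$-injective hypersurface diffeomorphic to a closed hyperbolic manifold. In dimension $3+1$ it is therefore compact whenever $M$ is not Haken.

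In dimension at least $4+1$ we describe every degeneration along a semialgebraic arc. Finitely many disjoint hyperbolic hypersurfaces are stretched into long necks modeled on $\HH^{n-1}\times\R$, and the holonomy of each complementary piece converges.
\end{abstract}

\maketitle

\section{Introduction}

The anti-de Sitter space $\mathrm{AdS}_{n+1}$ is the Lorentzian space form of curvature $-1$. In \cite{Ba1}, Barbot treats the discrete groups of isometries of $\mathrm{AdS}_3$ that preserve an achronal subset of the conformal boundary as analogues of Kleinian groups. He classifies them: the non-abelian ones are pairs of semi-conjugate Fuchsian representations. When the Cauchy surface is closed one recovers the theorem of Mess \cite{Me}, according to which the moduli space is a product of two Teichm\"uller spaces.

Higher dimensions are left aside in \cite{Ba1}. There the isometry group is simple, and no such parametrization is available. We address two global questions:
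\begin{itemize}
\item When is the space of spacetimes with a given Cauchy hypersurface compact?
\item When it is not, what happens to a spacetime that goes to infinity?
\end{itemize}
For Kleinian groups the answers are due to Thurston \cite{Th1,Th3}. The space of hyperbolic structures on an acylindrical $3$-manifold is compact, and in general only the interval bundles, or ``windows'', can break. We prove the Lorentzian counterparts of these statements.

\subsection{Compactness}
Throughout the paper $n\geq3$, $G=\mathrm{SO}_0(2,n)$, and $M$ is a closed $n$-manifold whose fundamental group $\Gamma$ is Gromov hyperbolic. Let $\cR(M)\subset\Hom(\Gamma,G)$ be the set of holonomies of oriented, time-oriented, maximal globally hyperbolic AdS-spacetimes with Cauchy hypersurface $M$. These spacetimes are often called quasi-Fuchsian, and their moduli space is $\cR(M)/G$. It is non-empty for hyperbolic manifolds and for many others \cite{LM,MST}.

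An \emph{essential hyperbolic hypersurface} is a connected, embedded, two-sided, $\pi_1$-injective hypersurface of $M$ which is diffeomorphic to a closed hyperbolic manifold.

\begin{thm}\label{thm.compact}
If $M$ contains no essential hyperbolic hypersurface, then $\cR(M)/G$ is compact. In particular $\cR(M)/G$ is compact for every non-Haken hyperbolic $3$-manifold $M$.
\end{thm}

\begin{rque}
Some hypothesis of this kind is necessary. If $M$ is hyperbolic and contains an embedded two-sided totally geodesic hypersurface, then bending along it \cite{JM} gives a divergent path of representations. This path stays in $\cR(M)$ by Theorem~\ref{thm.closed}.
\end{rque}

\subsection{Necks}
Every $\rho\in\cR(M)$ has a canonical Cauchy hypersurface $M_\rho$, the one with zero mean curvature. The model for its degenerations is a certain maximal hypersurface of $\mathrm{AdS}_{n+1}$, homothetic to $\HH^{n-1}\times\R$ (\S\ref{sub.split}). A \emph{neck} is a quotient of this hypersurface by a torsion-free uniform lattice of $\Isom(\HH^{n-1})$, acting on the factor $\R$ by translations. A neck is diffeomorphic to $N\times\R$, where $N$ is a closed hyperbolic manifold, its \emph{cross-section}.

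An \emph{arc} is a continuous semialgebraic map $\eps\mapsto\rho_\eps$ from an interval $]0,\eps_0[$ to $\cR(M)$. It is \emph{divergent} if $\tr\rho_\eps(\gamma)$ is unbounded as $\eps\to0$ for some $\gamma\in\Gamma$. Every non-compact moduli space contains a divergent arc.

\begin{thm}\label{thm.necks}
Let $n\geq4$ and let $(\rho_\eps)$ be a divergent arc. There are necks $\cN_1,\dots,\cN_m$, with $m\geq1$, having the following properties.
\begin{enumerate}
\item Let $K_i\subset\cN_i$ be compact collars of the cross-sections, of any length. For $\eps$ small there are pairwise disjoint $\pi_1$-injective embeddings $K_i\to M_{\rho_\eps}$, and the pulled back metrics converge smoothly to those of the necks.
\item Let $\Gamma'\subset\Gamma$ be the fundamental group of a component of the complement of the embedded cross-sections. Then the restriction of $\rho_\eps$ to $\Gamma'$ converges, after conjugation, as $\eps\to0$.
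\end{enumerate}
\end{thm}

Thus only necks break. In particular the Cauchy hypersurface cannot run to infinity by pinching alone. The next statement concerns the whole moduli space and not only arcs.

\begin{cor}\label{cor.trace}
Let $n\geq4$. Suppose that $\gamma\in\Gamma$ can be freely homotoped off every finite union of disjoint essential hyperbolic hypersurfaces. Then $\tr\rho(\gamma)$ is bounded on $\cR(M)$.
\end{cor}

\subsection{Trees}
Since $G$ has rank two, divergent sequences of representations naturally produce actions on two-dimensional buildings \cite{Pa}. These are much less restrictive than actions on trees. Causality allows us to come back to trees.

\begin{thm}\label{thm.trees}
Let $n\geq3$ and let $\Gamma'$ be a finitely generated subgroup of $\Gamma$. If the trace of some element of $\Gamma'$ is unbounded on $\cR(M)$, then $\Gamma'$ acts on a real tree without global fixed point.
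\end{thm}

This is what we use in dimension $3+1$. The key point is Proposition~\ref{pro.mu2}. It says that the \emph{second} singular value of the holonomy is controlled by the intrinsic distance on any convex Cauchy hypersurface, however strongly that hypersurface is bent.

\subsection{Earlier work}
Barbot \cite{Ba2} proved that being quasi-Fuchsian is a closed condition, and Beyrer and Kassel \cite{BK} extended this to all signatures. This makes $\cR(M)$ semialgebraic, and is our starting point. Explicit families of deformations come from bending and from the work of Monclair, Schlenker and Tholozan \cite{MST}. Mazzoli and Viaggi \cite{MV} obtained compactness results under an a priori bound on the diameter. In dimension $2+1$, degenerations are described by products of two trees \cite{Ou}. We know of no earlier topological criterion for compactness in higher dimension.

Several ideas are borrowed. The use of arcs and valuations is that of Culler, Morgan and Shalen \cite{CS,MS1}, and rescaled limits of negatively curved spaces are due to Bestvina and Paulin \cite{Be,Pau}. Lemma~\ref{lem.discrete} is a variant of the classical argument showing that limits of discrete faithful representations are discrete and faithful. Proposition~\ref{pro.class} extends to buildings the familiar fact that a Poincar\'e duality group of dimension $n$ splits only over subgroups of dimension at least $n-1$. The distinction between generic and pure lightlike achronal sets, which drives \S\ref{sub.blind}, comes from \cite{Ba1}.

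\subsection{Limitations}
We do not prove a converse to Theorem~\ref{thm.compact}. Theorem~\ref{thm.necks} describes arcs and not arbitrary sequences, and we have no analogue of it for $n=3$. We do not treat fundamental groups that are not Gromov hyperbolic.

\section{General notions}

\subsection{Achronal spheres}\label{sub.spheres}
Let $V=\R^{2,n}$, with quadratic form $Q$ and bilinear form $\langle\cdot,\cdot\rangle$. Then $\mathrm{AdS}_{n+1}=\{Q=-1\}$. Its conformal boundary $\mathrm{Ein}_n$ is the set of null rays, and we do not distinguish a ray from a vector spanning it. Every orthogonal splitting $V=\R^{0,n}\oplus\R^{2,0}$ identifies $\mathrm{Ein}_n$ with $\mathbb S^{n-1}\times\mathbb S^1$.

An \emph{achronal sphere} is the graph $\Lambda$ of a $1$-Lipschitz map $\mathbb S^{n-1}\to\mathbb S^1$. This notion does not depend on the splitting, and $\langle\xi,\eta\rangle\leq0$ for all $\xi,\eta\in\Lambda$. The following facts are immediate from the description as graphs.
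\begin{itemize}
\item The set of achronal spheres is compact, and none is strictly contained in another.
\item For every spacelike vector $u$, the function $\langle u,\cdot\rangle$ takes both signs on $\Lambda$.
\item The span of $\Lambda$ has codimension at most one.
\end{itemize}

As in \cite{Ba1}, $\Lambda$ is \emph{pure lightlike} if it contains two opposite rays $\pm y$, and \emph{generic} otherwise. In the first case $\Lambda\subset y^\perp$, so $\Lambda$ spans $y^\perp$. The line $\R y$ is then determined by $\Lambda$, and we call it the \emph{tip}.

\subsection{Spacetimes}
We may assume that $\cR(M)$ is non-empty. Each $\rho\in\cR(M)$ is faithful and discrete, and preserves a generic achronal sphere $\Lambda_\rho$. The spacetime is the quotient of the invisible domain from $\Lambda_\rho$, the manifold $M$ is aspherical, and $\Gamma$ is torsion-free \cite{Me,Ba2}. We use three known results.

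\begin{thm}[\cite{Ba2,BK}]\label{thm.closed}
The spheres $\Lambda_\rho$ are acausal, and $\cR(M)$ is a union of connected components of $\Hom(\Gamma,G)$.
\end{thm}

These references state the result without fixing the diffeomorphism type of the Cauchy hypersurface, which is locally constant.

\begin{thm}[\cite{SST}]\label{thm.maximal}
Every generic achronal sphere bounds a unique complete maximal spacelike hypersurface of $\mathrm{AdS}_{n+1}$. This hypersurface depends continuously on the sphere, for the topology of smooth convergence on compact sets.
\end{thm}

We denote by $\Sigma_\rho$ the maximal hypersurface bounded by $\Lambda_\rho$, so that $M_\rho=\rho(\Gamma)\backslash\Sigma_\rho$.

\begin{thm}[\cite{MST}]\label{thm.convex}
The spacetime associated with any $\rho\in\cR(M)$ contains a smooth spacelike convex Cauchy hypersurface.
\end{thm}

Here \emph{convex} means that, for a suitable choice of the unit normal $\nu$, the shape operator $B=d\nu$ is non-negative. By the Gauss equation, such a hypersurface has sectional curvature at most $-1$.

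We also recall three properties of the torsion-free hyperbolic group $\Gamma$. Its virtually nilpotent subgroups are cyclic. Commutation is transitive on non-trivial elements. If $c\neq1$ commutes with $gcg^{-1}$, then $c$ commutes with $g$. In particular, the centralizer of two non-commuting elements is trivial.

\subsection{The symmetric space}\label{sub.sym}
The symmetric space of $G$ is the set of negative definite planes $P\subset V$. Each such plane defines a Euclidean norm $|\cdot|_P$, obtained by changing the sign of $Q$ on $P$. The singular values of the identity map $(V,|\cdot|_P)\to(V,|\cdot|_{P'})$ are $e^{\pm\mu_1},e^{\pm\mu_2},1,\dots,1$, where $\mu_1\geq\mu_2\geq0$ depend on $(P,P')$.

We fix a base point $P_0$ and write $\mu_i(g)=\mu_i(P_0,gP_0)$. Thus $\|g\|=e^{\mu_1(g)}$ and $\|{\wedge^2}g\|=e^{\mu_1(g)+\mu_2(g)}$.

It is standard that a family of representations of $\Gamma$ on which each trace is bounded can be conjugated into a compact subset of $\Hom(\Gamma,G)$; see \cite{RS,Pa}. Since $\cR(M)$ is closed, $\cR(M)/G$ is compact as soon as every trace is bounded on $\cR(M)$.

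\subsection{The splitting case}\label{sub.split}
Let $y_+,y_-$ be null vectors with $\langle y_+,y_-\rangle=1$. Let $Y$ be their span and let $U=Y^\perp\cong\R^{1,n-1}$. Let $S\cong\partial\HH^{n-1}$ be the set of rays in one half of the null cone of $U$.

A \emph{split sphere} is the union of the lightlike segments joining $S$ to the two rays $y_+$ and $-y_-$, or to the two rays $-y_+$ and $y_-$. It is a generic achronal sphere. These two rays are the isolated extreme rays of its convex hull, so its stabilizer permutes them. Its maximal hypersurface is
\[
\Sigma_0=\Big\{\sqrt{\tfrac{n-1}{n}}\,u+\sqrt{\tfrac1n}\,y\Big\},
\]
where $u$ and $y$ run over the appropriate sheets of $\{Q=-1\}$ in $U$ and in $Y$. This hypersurface is homothetic to $\HH^{n-1}\times\R$, and the necks are its quotients.

\section{Convex hypersurfaces and trees}

\subsection{The second singular value}
For a point $x$ of a spacelike hypersurface, let $P_x$ be the plane spanned by $x$ and the unit normal at $x$.

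\begin{prop}\label{pro.mu2}
There is a constant $C$, depending only on $n$, with the following property. If $x,x'$ are joined by a geodesic of length $\ell$ in a smooth spacelike convex hypersurface of $\mathrm{AdS}_{n+1}$, then
\[
\mu_2(P_x,P_{x'})\leq \ell+C .
\]
\end{prop}

\begin{proof}
Let $x(t)$, $0\leq t\leq\ell$, be the geodesic. Let $e=\dot x$, let $\nu$ be the unit normal, and let $\kappa=\langle Be,e\rangle\geq0$. Then $\dot e=x+\kappa\nu$.

Fix a null vector $\xi$ and put
\[
a=-\langle x,\xi\rangle,\qquad b=-\langle e,\xi\rangle,\qquad c=-\langle\nu,\xi\rangle .
\]
Then $\dot a=b$ and $\dot b=a+\kappa c$. Since $\xi$ is null, $c^2\geq b^2-a^2$. Assume that
\begin{equation}\label{eq.cone}
b>a>0,\qquad c>0
\end{equation}
at $t=0$. This defines a non-empty open subset of the null cone. As long as \eqref{eq.cone} holds, $a$ increases and $\frac{d}{dt}(b^2-a^2)=2\kappa bc\geq0$. Hence \eqref{eq.cone} holds for all $t\in[0,\ell]$.

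Write $a=R\sinh\sigma$ and $b=R\cosh\sigma$, with $R,\sigma>0$. Then
\[
1-\dot\sigma=\kappa ac/R^2\geq0 .
\]
The vector $Z=\cosh\sigma\,x-\sinh\sigma\,e$ is unit timelike and orthogonal to $\xi$. It defines a path in the hyperbolic space of the Lorentzian vector space $\xi^\perp/\xi$. We have
\[
\dot Z=(1-\dot\sigma)(\cosh\sigma\,e-\sinh\sigma\,x)-\kappa\sinh\sigma\,\nu ,
\]
so $Q(\dot Z)\leq(1-\dot\sigma)^2$. The path therefore has length at most $\ell-\sigma(\ell)+\sigma(0)$.

The line $P_{x(t)}\cap\xi^\perp$ is spanned by the unit vector $Z'=(cx-a\nu)/\sqrt{a^2+c^2}$, and $0<-\langle Z,Z'\rangle\leq\cosh\sigma$. So $Z'(t)$ is at hyperbolic distance at most $\sigma(t)$ from $Z(t)$. Altogether
\[
d\big(Z'(0),Z'(\ell)\big)\leq\ell+2\sigma(0).
\]
The quotient norm induced by $|\cdot|_{P_{x(t)}}$ on $\xi^\perp/\xi$ is the Euclidean norm associated with $Z'(t)$. It changes by a factor at most $e^{\ell+2\sigma(0)}$ between $t=0$ and $t=\ell$. The norm of $\xi$ changes by a factor at most $e^{\mu_1}$. Hence, for every $\zeta\in\xi^\perp$,
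\[
|\xi\wedge\zeta|_{P_{x'}}\leq e^{\mu_1+\ell+2\sigma(0)}\,|\xi\wedge\zeta|_{P_x}.
\]

The bivectors $\xi\wedge\zeta$, with $\xi$ in an open subset of the null cone and $\zeta\in\xi^\perp$, span $\wedge^2V$. Indeed, by analyticity their span is unchanged if $\xi$ runs over the whole cone, and $\wedge^2V$ is an irreducible $G$-module. Choose a basis among them, with fixed coordinates in an orthonormal frame that begins with $x(0),\nu(0),e(0)$. We obtain $e^{\mu_1+\mu_2}\leq e^{\mu_1+\ell+C}$.
\end{proof}

\begin{rque}
In dimension $2+1$, on the boundary of the convex core, this corresponds to a known fact. The left and right earthquakes along the same lamination give a curve lengths that differ by at most twice its initial length.
\end{rque}

\subsection{Gromov products}
For $g\in G$, let $v_g$ be the isotropic line carrying the longest axis of the image under $g$ of the unit ball, as given by a Cartan decomposition. For $g,h\in G$, let $\delta(g,h)$ be the sine of the Euclidean angle between $v_g$ and $v_h$, and put
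\[
\eta(g,h)=\max\big(\delta(g,h),\|g\|^{-1},\|h\|^{-1}\big).
\]

\begin{lem}\label{lem.gromov}
If $\mu_2(g)$, $\mu_2(h)$ and $\mu_2(g^{-1}h)$ are at most $R$, then
\[
\|g^{-1}h\|\asymp\|g\|\,\|h\|\,\eta(g,h)^2 ,
\]
with constants depending only on $R$ and $n$.
\end{lem}

\begin{proof}
Use the Euclidean-orthogonal decomposition $V=\R y_+\oplus U\oplus\R y_-$, with blocks indexed by $+,0,-$. Let $a(\sigma)=\mathrm{diag}(\sigma,1,\sigma^{-1})$. Up to bounded factors on the right, $g=k_1a(\sigma)$ and $h=k_2a(\tau)$, where $\sigma=\|g\|$, $\tau=\|h\|$, and $k_1,k_2$ fix $P_0$. So we have to estimate $m=a(\sigma)^{-1}k\,a(\tau)$, where $k=k_1^{-1}k_2$, knowing that $\mu_2(m)$ is bounded.

The matrix $k$ is orthogonal for both the Euclidean norm and $Q$. This gives
\[
\delta^2=|k_{0+}|^2+k_{-+}^2,\qquad |k_{-0}|=|k_{0+}|,\qquad 2|k_{++}k_{-+}|\leq|k_{0+}|^2 .
\]
In particular $|k_{-+}|\lesssim\delta^2$. The blocks of $m$ that may be unbounded are
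\[
m_{-+}=\sigma\tau k_{-+},\quad m_{0+}=\tau k_{0+},\quad m_{-0}=\sigma k_{-0},\quad m_{++}=\tfrac\tau\sigma k_{++},\quad m_{--}=\tfrac\sigma\tau k_{--}.
\]
Each of them is $\lesssim\sigma\tau\eta^2$, and $1\leq\sigma\tau\eta^2$. This proves the upper bound.

For the lower bound, we have $\|m\|\geq\max(\sigma/\tau,\tau/\sigma)$ by submultiplicativity. It remains to show that $\|m\|\gtrsim\sigma\tau\delta^2$. This is clear if $|k_{-+}|\geq\delta^2/10$. Otherwise, consider the $2\times2$ minor of $m$ whose rows are $-$ and the direction of $k_{0+}$, and whose columns are $+$ and the direction of $k_{-0}$. Its absolute value is at least
\[
\sigma\tau\big(|k_{0+}|^2-|k_{-+}|\big)\geq\sigma\tau\delta^2/2 .
\]
It is also at most $\|{\wedge^2}m\|=e^{\mu_2(m)}\|m\|$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.trees}}
Let $\rho_k\in\cR(M)$ and $\gamma_0\in\Gamma'$ satisfy $|\tr\rho_k(\gamma_0)|\to\infty$. Let $S_k\subset\mathrm{AdS}_{n+1}$ be the universal cover of a convex Cauchy hypersurface (Theorem~\ref{thm.convex}). It is a $\mathrm{CAT}(-1)$ space. Fix a finite generating set $A$ of $\Gamma'$ and put
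\[
d_k=\inf_{x\in S_k}\max_{s\in A}d_{S_k}\big(x,\rho_k(s)x\big).
\]
Choose $x_k\in S_k$ realizing this infimum up to $1$.

\emph{First case: $(d_k)$ is unbounded.} Pass to a subsequence tending to infinity. An ultralimit of the rescaled pointed spaces $(\frac1{d_k}S_k,x_k)$ is a real tree, on which $\Gamma'$ acts without global fixed point \cite{Be,Pau}.

\emph{Second case: $(d_k)$ is bounded.} Conjugate $\rho_k$ so that $P_{x_k}=P_0$. By Proposition~\ref{pro.mu2}, the sequence $\mu_2(\rho_k(\gamma))$ is bounded for each $\gamma\in\Gamma'$.

Let $\mathbf A$ be the quotient of an ultrapower of $\R$ by its subgroup of bounded elements. It is a divisible ordered abelian group. Let $|\gamma|\in\mathbf A$ be the class of the sequence $\mu_1(\rho_k(\gamma))$. By Lemma~\ref{lem.gromov}, the Gromov product
\[
(\gamma,\gamma')=\tfrac12\big(|\gamma|+|\gamma'|-|\gamma^{-1}\gamma'|\big)
\]
is the class of $-\log\eta(\rho_k(\gamma),\rho_k(\gamma'))$. Since $\eta(g,h)\leq2\max(\eta(g,f),\eta(f,h))$, we get
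\[
(\gamma,\gamma')\geq\min\big((\gamma,\gamma''),(\gamma'',\gamma')\big).
\]
Hence $|\cdot|$ is a Lyndon length function. By Chiswell's theorem \cite{Ch}, it is the displacement of a base point for an action of $\Gamma'$ on an $\mathbf A$-tree.

Let $g=\rho_k(\gamma_0)$. As $\mu_2(g)$ is bounded, $g=g_1+O(1)$ with $g_1$ of rank one. From $g_1^2=(\tr g_1)g_1$ we get
\[
\|g^2\|\geq\|g\|\big(|\tr g|-O(1)\big).
\]
So $|\gamma_0^2|>|\gamma_0|$, which means that $\gamma_0$ acts hyperbolically on the $\mathbf A$-tree.

A finitely generated group acting on an $\mathbf A$-tree with a hyperbolic element also acts on a real tree without global fixed point \cite{MS1,Ch}. One works at the scale of the largest translation length among the generators and their pairwise products, and collapses the distances that are infinitesimal at this scale. \qed

\section{Arcs and the Bruhat--Tits building}

From now on $n\geq4$, and we fix an arc $(\rho_\eps)$. Semialgebraic functions have convergent Puiseux expansions. After replacing $\eps$ by a power of $\eps$, the arc is therefore a homomorphism $\Gamma\to\mathrm O(2,n)(F)$, where $F$ is the field of convergent real Laurent series.

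\subsection{The building}\label{sub.building}
We recall the description of the building $\cB$ of $\mathrm O(2,n)$ over the henselian field $F$ \cite{BT}. Choose null vectors $y_\pm,y'_\pm$ spanning two orthogonal planes of signature $(1,1)$, compatibly with $P_0$. Let $a_\eps(s,t)$ multiply $y_\pm$ by $\eps^{\mp s}$, multiply $y'_\pm$ by $\eps^{\mp t}$, and fix their orthogonal complement.

A point $p\in\cB$ is represented by a family
\[
p_\eps=g_\eps\,a_\eps(s,t),\qquad g\in\mathrm O(2,n)(F),\quad s,t\in\R .
\]
Two families represent the same point when $p_\eps^{-1}p'_\eps$ is bounded as $\eps\to0$. The entries of $p_\eps^{-1}p'_\eps$ are Laurent series multiplied by real powers of $\eps$. So this family converges as soon as it is bounded along one sequence $\eps_k\to0$.

The building is a complete $\mathrm{CAT}(0)$ simplicial complex of dimension $2$. Its triangles are the translates of the triangle with vertices $(s,t)=(0,0)$, $(1,0)$, $(\frac12,\frac12)$. The translates of the edge from $(0,0)$ to $(1,0)$ are \emph{long}, and the other edges are \emph{short}.

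An endpoint $v$ of a long edge is represented by some $g\in\mathrm O(2,n)(F)$. The long edges at $v$ then correspond bijectively to the isotropic lines of $V$, their \emph{directions}. The edge with direction $\R y_+$ is $s\mapsto g_\eps a_\eps(s,0)$, $0\leq s\leq1$, and its direction at the other endpoint is $\R y_-$. Two long edges at $v$ form a geodesic segment if their directions are not orthogonal.

After replacing $\eps$ by $\eps^2$, the group $\Gamma$ preserves the types of vertices. Thus the stabilizer $\Gamma_c$ of a cell $c$ fixes it pointwise.

\subsection{Limits}
Fix a sequence $\eps_k\to0$ and a non-principal ultrafilter $\omega$. We write $\rho_k,p_k,\Lambda_k,\Sigma_k$ for the objects attached to $\eps_k$. For $p\in\cB$, let
\[
\Lambda_p=\lim_\omega\,p_k^{-1}\Lambda_k .
\]
This is an achronal sphere, possibly pure lightlike.

Let $\widehat\Gamma_p$ be the subgroup of the ultrapower of $\Gamma$ formed by the sequences $(\gamma_k)$ for which $p_k^{-1}\rho_k(\gamma_k)p_k$ is $\omega$-bounded. Taking the limit defines a homomorphism
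\[
\bar\rho_p:\widehat\Gamma_p\to\mathrm O(2,n),
\]
whose image preserves $\Lambda_p$. The constant sequences in $\widehat\Gamma_p$ form the stabilizer $\Gamma_p$, and on $\Gamma_p$ the limit is a true limit as $\eps\to0$. Changing the representative of $p$ only conjugates $(\Lambda_p,\bar\rho_p)$. At an endpoint $v$ of a long edge, $\Gamma_v$ acts on the directions through $\bar\rho_v$.

Suppose that $p$ lies in the interior of an edge or a triangle $c$. An element of $\Gamma_c$ remains bounded when $(s,t)$ moves inside $c$. So all its matrix entries of non-zero weight along $c$ tend to $0$. Hence $\bar\rho_p(\Gamma_c)$ lies in the group $L$ of the following table, which also gives a natural projection $\pi$ of $L$.
\[
\begin{array}{l|l|l}
c & L & \text{target of }\pi\\ \hline
\text{long edge} & \R^*\times\mathrm O(1,n-1) & \Isom(\HH^{n-1})\\
\text{short edge} & \mathrm{GL}_2(\R)\times\mathrm O(n-2) & \Isom(\HH^2)\\
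\text{triangle} & (\R^*)^2\times\mathrm O(n-2) & \{1\}
\end{array}
\]

\subsection{Stabilizers}

\begin{lem}\label{lem.discrete}
Let $H$ be a non-abelian subgroup of $\widehat\Gamma_p$ such that $\bar\rho_p(H)$ lies in one of the three groups $L$. Then $\pi\circ\bar\rho_p$ is injective on $H$, with discrete image.
\end{lem}

\begin{proof}
The commutators of $L$ lie in the subgroup $L^1=\mathrm O(1,n-1)$, $\mathrm{SL}_2(\R)\times\mathrm O(n-2)$ or $\mathrm O(n-2)$ respectively. On $L^1$ the map $\pi$ is proper, and its kernel fixes $P_0$.

Let $g_1,g_2\in H$ be two elements that do not commute, and let $h_j\in H$ satisfy $\pi\bar\rho_p(h_j)\to1$. We must show that $h_j=1$ for $j$ large. Put $c=[h_j,g_i]$, with $i=1$ or $2$. For $j$ large, the images under $\bar\rho_p$ of $c$, $g_1cg_1^{-1}$ and $g_2cg_2^{-1}$ move $P_0$ by less than the Margulis constant of the symmetric space.

Each group $\rho_k(\Gamma)$ is discrete. So for $\omega$-almost every $k$, the $k$-th terms of these three elements generate a virtually nilpotent, hence cyclic, subgroup of $\Gamma$. If $c\neq1$, then $c$ commutes with $g_1$ and with $g_2$, which is impossible. So $h_j$ commutes with $g_1$ and $g_2$, and $h_j=1$.
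\end{proof}

Call a long edge $e$ \emph{full} if $\Gamma_e$ is non-abelian and $\pi\bar\rho_p(\Gamma_e)$ is a uniform lattice of $\Isom(\HH^{n-1})$, for $p$ interior to $e$. In what follows, homology of groups has coefficients in $\F$.

\begin{cor}\label{cor.homology}
For every triangle $c$ we have $H_{n-2}(\Gamma_c)=0$. For an edge $e$ we have $H_{n-1}(\Gamma_e)=\F$ if $e$ is long and full, and $H_{n-1}(\Gamma_e)=0$ otherwise.
\end{cor}

\begin{proof}
By Lemma~\ref{lem.discrete}, stabilizers of triangles are abelian, hence cyclic. The stabilizer of a short edge is cyclic or is the fundamental group of a hyperbolic surface. The stabilizer of a long edge is cyclic or is the fundamental group of a complete hyperbolic $(n-1)$-manifold. The statement follows because $n\geq4$.
\end{proof}

\section{Necks}

\subsection{A cohomology class}
Let $C_j$ be the module of simplicial $j$-chains of $\cB$ with coefficients in $\F$. It is the direct sum of the modules $\F[\Gamma/\Gamma_c]$, over the orbits of $j$-cells. Since $M$ is a closed aspherical manifold, Poincar\'e duality and Shapiro's lemma give natural isomorphisms
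\begin{equation}\label{eq.duality}
H^i(\Gamma;C_j)\cong H_{n-i}(\Gamma;C_j)\cong\bigoplus_{c}H_{n-i}(\Gamma_c).
\end{equation}

\begin{prop}\label{pro.class}
There is a class $\theta\in H^1(\Gamma;C_1)$ with the following properties.
\begin{enumerate}
\item Under \eqref{eq.duality}, $\theta$ is the sum of the fundamental classes $[\Gamma_e]$, over the $\Gamma$-orbits in an invariant set $\cE$ of full long edges. The set $\Gamma\backslash\cE$ is finite.
\item For every vertex $v$, the sum of the images of $[\Gamma_e]$ in $H_{n-1}(\Gamma_v)$ is zero. Here $e$ runs over the $\Gamma_v$-orbits of edges of $\cE$ at $v$.
\item If $\theta$ restricts to zero on a subgroup $\Gamma'$, then $\Gamma'$ fixes a point of $\cB$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $I$ be the kernel of the augmentation $C_0\to\F$. As $\cB$ is contractible, we have exact sequences
\[
0\to I\to C_0\to\F\to0,\qquad 0\to C_2\to C_1\to I\to0 .
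\]
Let $\theta_0\in H^1(\Gamma;I)$ be the coboundary of $1\in H^0(\Gamma;\F)$. By \eqref{eq.duality} and Corollary~\ref{cor.homology}, $H^2(\Gamma;C_2)=0$. So $\theta_0$ lifts to a class $\theta\in H^1(\Gamma;C_1)$.

Statement (1) follows from Corollary~\ref{cor.homology}. The image of $\theta$ in $H^1(\Gamma;C_0)$ is that of $\theta_0$, which is zero. This is statement (2).

If $\theta$ vanishes on $\Gamma'$, so does $\theta_0$. Then $1$ lifts to a $\Gamma'$-invariant $0$-chain, whose support is a non-empty finite invariant set. Its circumcenter is fixed by $\Gamma'$.
\end{proof}

Neither $\theta$ nor $\cE$ depends on the sequence $(\eps_k)$ or on $\omega$.

\subsection{Pure lightlike vertices}\label{sub.blind}
A full edge need not be visible in the geometry of the spacetimes. For example, a subgroup that preserves a totally geodesic $\HH^{n-1}$ for all $\eps$ may fix a whole line of full edges, even if the arc is constant. We use causality to show that the edges of $\cE$ are visible.

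\begin{defin}
An endpoint $v$ of a long edge $e$ is \emph{blind} for $e$ if $\Lambda_v$ is pure lightlike and its tip is the direction of $e$ at $v$.
\end{defin}

Parametrize a long edge by $s\mapsto g_\eps a_\eps(s,0)$, and let $\Lambda_s$ be the corresponding spheres. Write a vector as $\xi=\xi_U+\alpha y_++\beta y_-$, as in \S\ref{sub.split}, so that $\beta=\langle\xi,y_+\rangle$.

\begin{lem}\label{lem.push}
If $s<1$ and $\beta$ takes both signs on $\Lambda_s$, then the endpoint $s=1$ is blind. If $s>0$ and $\alpha$ takes both signs on $\Lambda_s$, then the endpoint $s=0$ is blind.
\end{lem}

\begin{proof}
To pass from $s$ to $1$, we apply $a_{\eps_k}(1-s,0)^{-1}$. It multiplies $\beta$ by a factor tending to infinity, and does not increase the other coordinates. So a sequence converging to a point of $\Lambda_s$ with $\beta\neq0$ is sent to a sequence converging to $\operatorname{sign}(\beta)\,y_-$. Hence $\Lambda_1$ contains $\pm y_-$. The second statement is symmetric.
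\end{proof}

\begin{lem}\label{lem.split}
Let $e$ be a full long edge without blind endpoint, and let $p$ be its midpoint. Then $\Lambda_p$ is a split sphere.
\end{lem}

\begin{proof}
The group $\bar\rho_p(\Gamma_e)$ acts on $U$ as a uniform lattice, up to sign. Its commutator subgroup fixes $Y$ pointwise, and the attracting fixed points of that subgroup are dense in $\partial\HH^{n-1}$.

The sphere $\Lambda_p$ is not orthogonal to any null vector of $U$. Otherwise, by invariance, it would be contained in $Y$. So $\Lambda_p$ contains one of the two rays over each of these attracting fixed points. By achronality all these rays lie in the same half of the null cone of $U$. Hence $\Lambda_p$ contains the sphere $S$ of rays in this half.

Let $\xi\in\Lambda_p$. Since $\langle\xi,\cdot\rangle\leq0$ on $S$, the component $\xi_U$ lies in the closed convex cone over $S$. Therefore $2\alpha\beta=-Q(\xi_U)\geq0$.

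As $y_++y_-$ is spacelike, $\alpha+\beta$ takes both signs on $\Lambda_p$. By Lemma~\ref{lem.push}, neither $\alpha$ nor $\beta$ does. So either $\alpha\geq0\geq\beta$ on all of $\Lambda_p$, or $\alpha\leq0\leq\beta$ on all of $\Lambda_p$. In both cases $\alpha\beta=0$ and $Q(\xi_U)=0$ for every $\xi\in\Lambda_p$. Thus $\Lambda_p$ is contained in a split sphere, and so is equal to it.
\end{proof}

\begin{prop}\label{pro.noblind}
No edge of $\cE$ has a blind endpoint.
\end{prop}

\begin{proof}
Suppose that $v_0$ is blind for $e_0\in\cE$, and let $\R y$ be the tip of $\Lambda_{v_0}$. The group $\Gamma_{v_0}$ preserves $\Lambda_{v_0}$, hence its tip, hence the edge $e_0$. So $\Gamma_{v_0}=\Gamma_{e_0}$, and $[\Gamma_{e_0}]$ is non-zero in $H_{n-1}(\Gamma_{v_0})$. By Proposition~\ref{pro.class}(2), there is another edge $e_1\in\cE$ at $v_0$. Let $\R y'$ be its direction.

We have $\Gamma_{e_1}\subset\Gamma_{v_0}=\Gamma_{e_0}$. Both edge stabilizers are fundamental groups of closed aspherical $(n-1)$-manifolds, so the index is finite. Hence $\bar\rho_{v_0}(\Gamma_{e_1})$ acts on $y^\perp/y$ as a uniform lattice, and fixes no isotropic line there. Since it fixes $\R y'$, we conclude that $\langle y,y'\rangle\neq0$.

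This has two consequences. First, $e_0\cup e_1$ is a geodesic segment. Second, $\langle\cdot,y'\rangle$ takes both signs on $\Lambda_{v_0}$, which contains $\pm y$. By Lemma~\ref{lem.push}, the other endpoint $v_1$ of $e_1$ is blind for $e_1$.

Repeating the argument, we obtain a geodesic ray $e_0,e_1,e_2,\dots$ made of edges of $\cE$, with decreasing stabilizers. Since $\Gamma\backslash\cE$ is finite, there are $i<j$ and $\gamma\in\Gamma$ with $\gamma(e_i,v_i)=(e_j,v_j)$. The $\gamma$-translates of $e_i\cup\dots\cup e_{j-1}$ form a local geodesic, hence a geodesic line, along which $\gamma$ acts by a non-trivial translation.

On the other hand, $\gamma\Gamma_{e_i}\gamma^{-1}=\Gamma_{e_j}\subset\Gamma_{e_i}$. By Mostow rigidity, $\Gamma_{e_i}$ is co-Hopfian and has finite outer automorphism group. So some positive power of $\gamma$ acts on $\Gamma_{e_i}$ as an inner automorphism. The centralizer of $\Gamma_{e_i}$ in $\Gamma$ is trivial, so this power belongs to $\Gamma_{e_i}$. It then fixes $e_i$, a contradiction.
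\end{proof}

\subsection{Geometric limits}
We now show that no other elements of $\Gamma$ appear in the limit at an edge of $\cE$.

\begin{lem}\label{lem.constant}
Let $p,p'$ be the midpoints of edges $e,e'\in\cE$. Let $\gamma_k\in\Gamma$ be such that $(p_k')^{-1}\rho_k(\gamma_k)p_k$ is $\omega$-bounded. Then $\gamma_k$ is equal to a fixed element $\gamma$ for $\omega$-almost every $k$, and $\gamma e=e'$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem.split} and Proposition~\ref{pro.noblind}, $\Lambda_p$ is a split sphere. It is preserved by $\bar\rho_p(\widehat\Gamma_p)$. So a subgroup of $\widehat\Gamma_p$ of index at most $2$, containing $\Gamma_e$, is mapped into $\R^*\times\mathrm O(1,n-1)$. By Lemma~\ref{lem.discrete}, this subgroup embeds discretely in $\Isom(\HH^{n-1})$. As $\Gamma_e$ is a lattice, it has finite index in $\widehat\Gamma_p$.

The sequences $(\gamma_k^{-1}h'\gamma_k)$, for $h'\in\Gamma_{e'}$, form a subgroup of $\widehat\Gamma_p$. A subgroup of finite index in it is contained in $\Gamma_e$. So there are non-commuting elements $h_1',h_2'\in\Gamma_{e'}$ and elements $h_1,h_2\in\Gamma_e$ such that $\gamma_k^{-1}h_i'\gamma_k=h_i$ for $\omega$-almost every $k$. These two equations have at most one solution $\gamma$ in $\Gamma$. Finally, $\gamma p=p'$ by \S\ref{sub.building}.
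\end{proof}

\subsection{Proof of Theorem~\ref{thm.necks}}
If $\cE$ were empty, $\Gamma$ would fix a point $p\in\cB$ by Proposition~\ref{pro.class}(3). Then $p_\eps^{-1}\rho_\eps p_\eps$ would converge, and the arc would not be divergent. So $\cE$ is non-empty. Let $e_1,\dots,e_m$ represent its orbits, with midpoints $p^1,\dots,p^m$.

Each $\Lambda_{p^i}$ is a split sphere, and in particular is generic. By Theorem~\ref{thm.maximal}, the hypersurfaces $(p^i_k)^{-1}\Sigma_k$ converge smoothly along $\omega$ to a copy of $\Sigma_0$. Let $\cN_i$ be the quotient of this copy by $\bar\rho_{p^i}(\Gamma_{e_i})$. It is a neck, and its isometry class does not depend on $(\eps_k)$ or on $\omega$.

The conjugated representations of $\Gamma_{e_i}$ converge, and so do the hypersurfaces on which they act. Let $K_i\subset\cN_i$ be a compact collar. By the usual partition of unity argument, for $\omega$-almost every $k$ there are immersions $K_i\to M_{\rho_k}$ which induce the inclusion $\Gamma_{e_i}\subset\Gamma$, and whose lifts converge smoothly to the inclusion in $\Sigma_0$.

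Suppose that two points of $\bigsqcup K_i$, lying in $K_i$ and $K_j$, have the same image for $\omega$-almost every $k$. Lift them to compact fundamental domains. We get elements $\gamma_k$ such that $(p^j_k)^{-1}\rho_k(\gamma_k)p^i_k$ sends a bounded sequence of points and unit normals to another one. These isometries are therefore bounded. By Lemma~\ref{lem.constant}, $i=j$ and $\gamma_k$ is a fixed element of $\Gamma_{e_i}$. The lifted immersions are equivariant, and injective on any given compact set for $\omega$-almost every $k$. So the two points coincide.

Hence the immersions are pairwise disjoint embeddings. Since $(\eps_k)$ and $\omega$ were arbitrary, this holds for all small $\eps$. This proves (1).

Let $N_i\subset M$ be the embedded cross-sections. The hypersurface $N_i$ represents the generator $[\Gamma_{e_i}]$ of $H_{n-1}(M;\F[\Gamma/\Gamma_{e_i}])$. So $\theta$ is the sum of the classes Poincar\'e dual to the $N_i$, and it restricts to zero on the complement of $\bigcup N_i$. Thus it vanishes on the fundamental group $\Gamma'$ of each complementary component. By Proposition~\ref{pro.class}(3), $\Gamma'$ fixes a point $p\in\cB$. Hence $p_\eps^{-1}\rho_\eps p_\eps$ converges on $\Gamma'$. This proves (2). \qed

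\subsection{Proof of Corollary~\ref{cor.trace} and Theorem~\ref{thm.compact}}
By Theorem~\ref{thm.closed}, $\cR(M)$ is a semialgebraic set. Suppose that $\tr\rho(\gamma)$ is unbounded on it. By the curve selection lemma \cite{BCR}, this trace tends to infinity in absolute value along some arc.

If $n\geq4$, Theorem~\ref{thm.necks} provides a non-empty finite family of disjoint essential hyperbolic hypersurfaces. By part (2) of that theorem, $\gamma$ is not conjugate into the fundamental group of any complementary component. This proves Corollary~\ref{cor.trace}. It also proves Theorem~\ref{thm.compact} for $n\geq4$, since by \S\ref{sub.sym} some trace is unbounded when $\cR(M)/G$ is not compact.

Let now $n=3$, and suppose that $\cR(M)/G$ is not compact. By Theorem~\ref{thm.trees}, $\Gamma$ acts on a real tree without global fixed point. The manifold $M$ is orientable and irreducible, its universal cover being $\R^3$. Morgan and Shalen \cite{MS2} proved that a closed orientable irreducible $3$-manifold whose group admits such an action contains a two-sided incompressible surface. This surface is not a torus because $\Gamma$ is Gromov hyperbolic. It is therefore an essential hyperbolic hypersurface. \qed

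\end{document}
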